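\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}
\newenvironment{ProofOf}[1]{\par\noindent{\bf Proof of #1:}}{\hspace*{\fill}$\Box$\par\medskip}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Qb{\overline{\Q}}
\def\m{{\mathfrak m}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}

\title{The proportion of hypersurfaces over $\Q$ that have a point close to a given line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Poonen and Voloch conjectured that $100\%$ of the hypersurfaces of degree $d>n+1$ in $\P^n$ over $\Q$ have no rational point. For $d$ large in terms of $n$ and $\eps$, we prove this for the points $P$ that lie within $H(P)^{-\eps}$ of a given line, in the real or $p$-adic sense. The result is unconditional, puts no limit on the height $H(P)$, and covers all algebraic points of bounded degree at once. In particular, almost no plane curve of degree $d\ge100$ has a rational point with a coordinate smaller than $H(P)^{1-10/\sqrt d}$, or an integral point over any number field of degree at most $(d/100)^{1/4}$.
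\end{abstract}

\section{Introduction}

A hypersurface of degree $d$ in $\P^n$ over $\Q$, where $n\ge2$, is given by a form $F(x_0,\ldots,x_n)$ of degree $d$ with integer coefficients. Let $h(F)$ be the largest absolute value of these coefficients. We are interested in how often such a form has a rational zero, when $F$ is chosen at random subject to $h(F)\le B$ and $B\to\infty$.

Poonen and Voloch \cite[Thm.\ 3.6]{PV} showed that, except for conics, a positive proportion of hypersurfaces have points everywhere locally. Bhargava, Cremona and Fisher \cite{BCF} computed this proportion for plane cubics. The global behaviour is predicted by \cite[Conj.\ 2.2]{PV}. When $d\le n$, almost all of the locally soluble hypersurfaces should have a rational point. This has been proved by Browning, Le Boudec and Sawin \cite{BLS} and, for cubic surfaces, by Browning and Zanoli \cite{BZ}. For plane cubics, which lie on the boundary $d=n+1$, Bhargava \cite{Bh} showed that a positive proportion have a rational point and a positive proportion fail the Hasse principle.

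When $d>n+1$, almost no hypersurface should have a rational point. This half of the conjecture is open for every $d$ and every $n\ge 2$. Counting the forms through each point excludes the points of height up to a fixed power of $B$, but says nothing about larger points. (For diagonal equations, Dietmann and Marmon \cite{DM} exclude those by assuming the $abc$ conjecture.) Our aim is to prove the conjecture, at all heights, for the points in a neighbourhood of a line.

To state the result, extend each absolute value $|\cdot|_v$ of $\Q$ to $\Qb$. Let $L$ be the line $x_2=\cdots=x_n=0$, and for $P=[x_0:\cdots:x_n]\in\P^n(\Qb)$ put
\[
\dist_v(P)=\frac{\max\{|x_2|_v,\ldots,|x_n|_v\}}{\max\{|x_0|_v,\ldots,|x_n|_v\}}.
\]
Let $\delta_v(P)$ be the least value of $\dist_v$ on the Galois conjugates of $P$, and let $H(P)$ be the absolute multiplicative height. Given a finite set $S$ of places of $\Q$ and $0<\eps\le1$, we call $P$ {\it $(S,\eps)$-close} if
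\[
\prod_{v\in S}\delta_v(P)\le H(P)^{-\eps}.
\]
The {\it degree} of $P$ is $[\Q(P):\Q]$.

\begin{thm}\label{main}
Let $n\ge2$, $e\ge1$ and $0<\eps\le1$. There is a number $d_0=d_0(n,e,\eps)$ with the following property. For every $d\ge d_0$ and every finite set $S$, there exists $\kappa>0$ such that
\[
\frac{\#\{F: h(F)\le B \mbox{ and $F$ has an $(S,\eps)$-close zero of degree}\le e\}}{\#\{F:h(F)\le B\}}=O(B^{-\kappa}).
\]
\end{thm}

Thus, for large $d$, almost no form has a zero in coprime integers in which all but two of the variables are at most $H^{1-\eps}$ in absolute value, where $H$ is the height of the zero. Local obstructions do not account for this: when $d$ is odd, for instance, every hypersurface has a real point on $L$. One cannot take $\kappa>1$, since $F(1,0,\ldots,0)$ vanishes with probability about $1/2B$.

For plane curves we obtain an explicit value of $d_0$.

\begin{thm}\label{plane}
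When $n=2$, Theorem~\ref{main} holds with $d_0=100e^4/\eps^2$.
\end{thm}

Take $\infty\in S$. Applying Theorem~\ref{plane} first with $e=1$ to each coordinate line, and then with $\eps=1$ to the line at infinity, we deduce:

\begin{cor}
Let $d\ge100$, and fix a finite set $S_0$ of primes.
\begin{enumerate}
\item For $100\%$ of ternary forms of degree $d$, there is no zero $P$ in coprime integers with a coordinate that vanishes or whose prime-to-$S_0$ part is at most $H(P)^{1-10/\sqrt d}$.
\item For $100\%$ of polynomials $f\in\Z[x,y]$ of degree $d$, the equation $f(x,y)=0$ has no solution in the $S_0$-integers of any number field of degree at most $(d/100)^{1/4}$.
\end{enumerate}
\end{cor}

The proof also gives a statement about individual hypersurfaces, in which the number of large close points is bounded independently of the coefficients.

\begin{thm}\label{uniform}
Let $d\ge d_0$. There are a nonzero polynomial $\Delta$ in the coefficients of $F$ and a constant $C=C(n,d,e,\eps,S)$ such that every form with $\Delta(F)\ne0$ has at most $C$ zeros that are $(S,\eps)$-close, of degree at most $e$, and of height greater than $(2h(F))^C$.
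\end{thm}

Our starting point is that the hypersurfaces $F+cx_n^d=0$ all agree to order $d$ along $L$. Their close points therefore solve one and the same approximation problem, and we show that this problem has far fewer solutions than there are values of $c$. We apply the Subspace Theorem to functions vanishing to high order, following Faltings and W\"ustholz \cite{FW} and Corvaja and Zannier \cite{CZ1}. The closest earlier results that we know concern a single variety. They are the bounds of Corvaja and Zannier \cite{CZ2} for the number of integral points on a curve, the approximation theorems of McKinnon and Roth \cite{MR}, and the work of Levin \cite{Le} on integral points of bounded degree. To count points rather than subspaces, uniformly in the pencil, we alternate the quantitative Subspace Theorem \cite{Ev} with the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}.

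We emphasize that we do not prove the conjecture of Poonen and Voloch itself. The method requires the points to approximate finitely many targets at finitely many places, and it gives no information about points far from $L$.

In Section~\ref{sec:len} we bound the contact between a general hypersurface and a subvariety of small degree. Theorems~\ref{main} and~\ref{uniform} are proved in Section~\ref{sec:pf}. In Section~\ref{sec:plane} we make the parameters explicit for plane curves and so prove Theorem~\ref{plane}.

\section{Some lengths of local rings}\label{sec:len}

We use the affine coordinates $y_i=x_i/x_0$ for $1\le i\le n$, and write $f(y)=F(1,y)$. The maximal ideal of a point $\Theta\in\C^n$ is denoted $\m_\Theta$.

\subsection{Systems of eliminants}

Let $1\le r\le n$ and $E\ge1$. An {\it $(r,E)$-system} is a family $G=(G_I)$ of nonzero polynomials of degree at most $E$, indexed by the subsets $I\subset\{1,\ldots,n\}$ of size $r+1$, in which $G_I$ involves only the $y_i$ with $i\in I$. For $r=n$ the family is empty. Up to scaling each member, the $(r,E)$-systems form a product of projective spaces.

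Any $\Q$-irreducible subvariety $Z\subset\A^n$ of dimension $r$ and degree at most $E$ is annihilated by an $(r,E)$-system with integer coefficients. Indeed, each coordinate projection of $Z$ to $\A^{r+1}$ lies in a hypersurface of degree at most $E$. Conversely, the zero set of an $(r,E)$-system has dimension at most $r$, and by B\'ezout's inequality its components have degree at most $E^n$.

For a polynomial $g$ and an integer $A\ge1$, put
\[
\lambda_A(G,g,\Theta)=\dim\,\C[y]/(G,\,g,\,\m_\Theta^A).
\]

\begin{lem}\label{lem:g}
Given $r$ and $E$, there are a polynomial $g$ with $g(0)=0$ and an integer $m\ge1$ such that $\lambda_A(G,g,0)\le mA^{r-1}$ for all $(r,E)$-systems $G$ and all $A\ge1$.
\end{lem}

\begin{proof}
The irreducible curves in $\A^n$ of degree at most $E^n$ form a family of finite dimension, say less than $k$. On each of them some $y_i$ is nonconstant, so that $y_i,\ldots,y_i^k$ are linearly independent there. Hence a general polynomial $g$ of degree $k$ with $g(0)=0$ vanishes identically on none of these curves.

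For every $G$, the zero set of $(G,g)$ then has dimension at most $r-1$. Let $\cO$ be the local ring of $\A^n$ at $0$, with maximal ideal $\m$. There are linear forms $z=(z_1,\ldots,z_{r-1})$, depending on $G$, such that $\cO/(G,g,z)$ has finite length.

Let $U_m$ be the set of $G$ such that $\dim\cO/(G,g,z,\m^{m+1})\le m$ for some $z$. This is a Zariski open set. If the inequality holds, then two consecutive quotients $\cO/(G,g,z,\m^i)$ with $0\le i\le m+1$ coincide, so $\dim\cO/(G,g,z)\le m$ by Nakayama's lemma. The sets $U_m$ are therefore increasing, and they cover the space of systems. So one of them is the whole space. For this $m$, the ring $\cO/(G,g,\m^A)$ is generated by $m$ elements as a module over $\C[z]/(z)^A$, and the latter has dimension at most $A^{r-1}$.
\end{proof}

\subsection{General hypersurfaces}

Fix $d$. We call a quadruple $(r,E,A,\lambda)$ of positive integers {\it admissible} if $A\le d$ and some polynomial $g$ of degree at most $d$, with $g(0)=0$, satisfies $\lambda_A(G,g,0)\le\lambda$ for all $(r,E)$-systems $G$. The {\it centres} of a form $F$ are the points $\Theta=(\theta,0,\ldots,0)$ with $f(\Theta)=0$.

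\begin{lem}\label{lem:Delta}
Suppose given finitely many admissible quadruples. There is a nonzero homogeneous polynomial $\Delta$ over $\Z$ in the coefficients of $F$ such that:
\begin{enumerate}
\item $\Delta$ is divisible by the coefficient of $x_1^d$ and by the discriminant of the binary form $F(x_0,x_1,0,\ldots,0)$;
\item if $F$ is a complex form with $\Delta(F)\ne0$, then $\lambda_A(G,f,\Theta)\le\lambda$ for each given quadruple, each $(r,E)$-system $G$ and each centre $\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $R=\C[y]/\m_\Theta^A$ has a basis of monomials in $y-\Theta$. Let $q$ be their number. Let $\Phi$ be the matrix whose columns express, in this basis, the products of these monomials with $f$ and with the $G_I$. Its entries are polynomials over $\Z$ in $\theta$ and the coefficients of $F$ and $G$. We have $\lambda_A(G,f,\Theta)>\lambda$ if and only if $\Phi$ has rank less than $q-\lambda$.

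Let $N$ be the number of coefficients of $F$. The pairs $(F,\theta)$ with $f(\Theta)=0$ form a vector bundle of rank $N-1$ over $\A^1$, which is irreducible of dimension $N$. Since the space of systems is projective, the pairs for which the rank is too small for some $G$ form a closed subset defined over $\Q$. It omits the pair $f=g$, $\theta=0$, so it has dimension less than $N$. Its image in the space of forms is thus a cone that is not Zariski dense. Choose a nonzero homogeneous polynomial over $\Z$ vanishing on this cone for each quadruple, and multiply these together with the two polynomials in~1.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:pf}

\subsection{Outline of the proof}

We fix a form $F$ and an index $j\ge2$, and consider together the close points on all members of the pencil
\begin{equation}\label{pencil}
F+cx_j^d=0,\qquad c\in\Z,\quad |c|\le2B.
\end{equation}
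Suppose that some of them lie on a subvariety $Z$ of dimension $r$ and small degree. The polynomials of degree $D$ give about $D^r$ independent functions on $Z$. By Section~\ref{sec:len}, it takes only about $A^{r-1}$ conditions to make such a function as small at our points as the $A$-th power of their distance to a centre. We may therefore take $A$ to be a large multiple of $D$.

This forces the points onto a few hypersurface sections of $Z$. For points of comparable height we use a determinant, and the height of $Z$ plays no role. For larger points we use the Subspace Theorem, which needs equations of small height. We obtain those from the smaller points themselves. After $n$ steps, few points remain, and so few values of $c$.

\subsection{Preliminaries}

Enlarging $S$ only adds close points, so we assume $\infty\in S$. We fix finitely many admissible quadruples, to be chosen in Section~\ref{sec:concl}, and let $\Delta$ be as in Lemma~\ref{lem:Delta}.

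Let $Z\subset\A^n$ be a $\Q$-irreducible subvariety of dimension $r\ge1$. We call $Z$ {\it suitable} if one of our quadruples $(r,E,A,\lambda)$ has $\deg Z\le E$, and there is a set $\cM$ of $\mu$ monomials of degree at most $D$, linearly independent on $Z$, such that
\begin{equation}\label{suit}
\mu\ge2e\lambda\qquad\mbox{and}\qquad \eps A\ge2e(D+2e).
\end{equation}
Note that then $D+2e\le d/2$. An {\it $\cM$-hypersurface} is the zero set of a nonzero rational linear combination of $\cM$. It does not contain $Z$. Since \eqref{suit} remains true when $e$ is decreased, we may treat each degree separately, and we consider only points of degree exactly $e$.

Let $B\ge3$ be an integer, and let $h(F)\le B$ and $\Delta(F)\ne0$. Put $F_\infty=F/B$, and $F_v=F$ for finite $v$, and define
\[
T=T(F)=\max\Bigl\{2,\ \max_{v\in S}|\Delta(F_v)|_v^{-1}\Bigr\}.
\]
All constants depend only on $n,d,e,\eps,S$ and the quadruples, and $C$ may change from line to line. We have $T\le B^C$. We write $U\preceq V$ to mean $U\le T^CV$, and $\|\cdot\|_v$ for the maximum norm.

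\begin{lem}\label{lem:centre}
There is a constant $C_1$ with the following property. Let $v\in S$, and let $P\in\P^n(\Qb)$ lie on a member of \eqref{pencil}, with $\dist_v(P)\le T^{-C_1}$. Then $x_0\ne0$, and some centre $\Theta$ satisfies $\|y-\Theta\|_v\le1$ and $\|y-\Theta\|_v\preceq\dist_v(P)$.
\end{lem}

\begin{proof}
Write $\phi=F_v(x_0,x_1,0,\ldots,0)=a\prod_\theta(x_1-\theta x_0)$. By Lemma~\ref{lem:Delta} we have $|a|_v\succeq1$ and $|\disc\phi|_v\succeq1$. Hence $|\theta|_v\preceq1$ for every root, and $|\theta-\theta'|_v\succeq1$ for distinct roots.

Put $\delta=\dist_v(P)$, and scale $P$ so that $\max\{|x_0|_v,|x_1|_v\}=1$. Then \eqref{pencil} gives $|\phi(x_0,x_1)|_v\ll\delta$. If $|x_1|_v=1$, this implies $|a|_v\ll|x_0|_v+\delta$. So $|x_0|_v\succeq1$ in all cases, provided $C_1$ is large. It follows that $|y_i|_v\preceq\delta$ for $i\ge2$, and that $\prod_\theta|y_1-\theta|_v\preceq\delta$. All factors but the smallest are $\succeq1$, so the smallest is $\preceq\delta$. Increasing $C_1$ ensures $\|y-\Theta\|_v\le1$.
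\end{proof}

Let $\Sigma$ be the set of $(S,\eps)$-close points of degree $e$ that lie on some member of \eqref{pencil} and have height at least $T^{C_0}$. The constant $C_0$ will be taken large enough for the finitely many estimates below. The constants implied by $\ll$ and $\preceq$ in those estimates do not depend on it.

We divide $\Sigma$ into classes. Fix an integer $Q\ge d|S|/\eps$. For $P\in\Sigma$ and $v\in S$, let $\eps_v$ be the largest multiple of $1/Q$ in $[0,1]$ with $\delta_v(P)\le H(P)^{-\eps_v}$. Then
\begin{equation}\label{epsv}
\sum_{v\in S}\eps_v\ge(1-1/d)\eps.
\end{equation}
Put $K=\Q(P)$. Choose a place $w_v$ of $K$ above $v$ at which the minimum defining $\delta_v(P)$ is attained, and let $k_v$ be its local degree. Exactly $k_v$ embeddings $\sigma:K\to\Qb$ induce $w_v$. If $\eps_v>0$ and $C_0\ge QC_1$, then Lemma~\ref{lem:centre} attaches a centre to each of these $k_v$ points $\sigma P$. Let $\mathcal T_v$ be the set of these centres, and let $\mathcal T_v$ be empty if $\eps_v=0$. In particular $\Sigma\subset\A^n$. A {\it class} consists of the points with given $(\eps_v,k_v,\mathcal T_v)_{v\in S}$. There are $O(1)$ classes.

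Until Section~\ref{sec:concl} we fix a class, and a suitable $Z$ with its data. For a system $G$ with integer coefficients, $h(G)$ denotes the largest of their absolute values.

\begin{lem}\label{lem:basis}
Let $G$ be an $(r,E)$-system over $\Z$, and let $v\in S$. The $\Qb$-span of $\cM$ has a basis $s_{1v},\ldots,s_{\mu v}$ such that:
\begin{enumerate}
\item its matrix with respect to $\cM$ has determinant $\pm1$ and entries of absolute value at most $1$ at $v$;
\item these entries lie in a number field of degree at most $d^e$, and have height at most $(Bh(G))^C$;
\item if $y$ is a zero of $G$ on a member of \eqref{pencil}, and $\|y-\Theta\|_v\le1$ with $\Theta\in\mathcal T_v$, then $|s_{iv}(y)|_v\preceq\|y-\Theta\|_v^A$ for all $i\le\mu-k_v\lambda$.
\end{enumerate}
The constant in {\rm 3} does not depend on $G$.
\end{lem}

\begin{proof}
Divide each $G_I$ by a coefficient that is largest at $v$, and put $f_v=F_v(1,y)$. For $\Theta\in\mathcal T_v$, form the ring $R$ and the matrix $\Phi$ of Lemma~\ref{lem:Delta} from $f_v$ and $G$, now over $\Qb$. Put $q'=\max\{q-\lambda,0\}$.

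We claim that some $q'\times q'$ minor of $\Phi$ is $\succeq1$ at $v$. Regard $\theta$ and the coefficients of $F$ and $G$ as variables, and select one coefficient $u_I$ from each $G_I$. By Lemma~\ref{lem:Delta} and the Nullstellensatz, a power of $\Delta(F)\prod_Iu_I$ lies in the ideal generated over $\Q$ by $f(\Theta)$ and these minors. There are finitely many selections, so we have finitely many fixed identities. Evaluate the appropriate one at our data, for which $u_I=1$, $f_v(\Theta)=0$ and $|\theta|_v\preceq1$. The claim follows.

The columns of such a minor span a subspace $U_\Theta\subset R$ of codimension at most $\lambda$. By Cramer's rule, each $u\in U_\Theta$ is a combination of these columns with coefficients $\preceq\|u\|_v$. Let $W$ consist of the elements of the span of $\cM$ whose images lie in $U_\Theta$ for every $\Theta\in\mathcal T_v$. It has codimension at most $k_v\lambda$. Take the basis of $W$ that restricts to the identity matrix at the positions of a Pl\"ucker coordinate largest at $v$, and append the monomials at the other positions. Then 1 holds. So does 2, since the entries are fixed rational functions, from a finite list, of the coefficients of $F$ and $G$ and at most $e$ roots $\theta$.

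If $s$ is one of the basis vectors of $W$, then
\[
s=\sum_Ia_IG_I+bf_v+\rho\qquad\mbox{with }\rho\in\m_\Theta^A.
\]
Here $a_I$ and $b$, and hence also $\rho$, have bounded degree and coefficients $\preceq1$ at $v$. At a point $y$ as in 3 we have $G_I(y)=0$ and $|f_v(y)|_v\le2|y_j|_v^d$. As $j\ge2$ and $d\ge A$, this proves 3.
\end{proof}

We regard $s_{iv}$ also as a linear form $\ell_{iv}$ on $\Q^{\cM}$. To an algebraic point $P$ with coordinates $y$, and an element $\omega\in K=\Q(P)$, we attach the rational vector
\[
X(P,\omega)=\bigl(\Tr_{K/\Q}(\omega\,M(y))\bigr)_{M\in\cM}.
\]
Suppose that these vectors lie in a rational hyperplane as $\omega$ runs over a basis of $K$. Since the trace form is nondegenerate, $P$ then lies on the corresponding $\cM$-hypersurface.

\begin{lem}\label{lem:vectors}
Fix an integer $t_0\ge e$, and let $C_0$ be large in terms of $t_0$. For each $Y\ge T^{C_0}$ there are positive numbers $\beta_{iv}\le Y^{2d}$ with
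\[
\prod_{v\in S}\prod_{i=1}^\mu\beta_{iv}\le Y^{-1}
\]
and with the following property. Let $G$ and $\ell_{iv}$ be as above, and let $P$ be a zero of $G$ in our class with $Y\le H(P)\le Y^{1+1/d}$. Then there are $\omega_1,\ldots,\omega_{t_0}\in K$, any $e$ of which form a basis, such that each $X(P,\omega_t)$ is $S$-integral and satisfies $|\ell_{iv}(X(P,\omega_t))|_v\le\beta_{iv}$ for all $i$ and $v$.
\end{lem}

\begin{proof}
Write $H=H(P)$. For a place $w$ of $K$, let $|\cdot|_w$ extend the usual absolute value on $\Q$, let $n_w$ be the local degree, and put $H_w=\max\{1,\|y\|_w\}$. Thus $\prod_wH_w^{n_w}=H^e$. Some linear combination $\alpha$ of the $y_i$ with bounded integer coefficients generates $K$. It has height $\ll H$, so the discriminant of its minimal polynomial gives
\[
|\disc K|^{1/2}\ll H^{e(e-1)}.
\]

Put $\Omega_v=Y^{A\eps_v/e}$. Put $\Lambda_\infty=c_1Y^{(1+1/d)(D+2e-2)}$ for a large constant $c_1$, and $\Lambda_v=1$ for finite $v$. Define
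\[
b_w=\begin{cases}
\Lambda_v\Omega_v^{e/k_v-1}&\mbox{if $w=w_v$ with $v\in S$},\\
\Lambda_v\Omega_v^{-1}&\mbox{if $w$ is any other place above $v\in S$},\\
1&\mbox{if $w$ does not lie above $S$}.
\end{cases}
\]
Then $\prod_wb_w^{n_w}=\Lambda_\infty^e$, and so
\[
\prod_w\bigl(b_wH_w^{-(D+e-1)}\bigr)^{n_w}\ge c_1^eH^{e(e-1)}.
\]
By Minkowski's theorem there is a nonzero $\omega\in K$ with $|\omega|_w\le b_wH_w^{-(D+e-1)}$ for all $w$. (Rounding these bounds into the value groups at the finite places above $S$ costs a constant, which $c_1$ absorbs.)

Set $\omega_t=\omega(\alpha-t)^{e-1}$. Any $e$ of these form a basis, by Vandermonde's determinant, and the vectors $X(P,\omega_t)$ are $S$-integral. We have
\[
\ell_{iv}(X(P,\omega_t))=\sum_\sigma\sigma(\omega_t)\,s_{iv}(\sigma y).
\]
The term of an embedding that induces $w$ is $\ll b_w$. Now suppose that $i\le\mu-k_v\lambda$, that $\eps_v>0$, and that $\sigma$ induces $w_v$. Lemmas~\ref{lem:centre} and~\ref{lem:basis} give $|s_{iv}(\sigma y)|_v\preceq H^{-A\eps_v}\le\Omega_v^{-e}$, so this term is $\preceq\Lambda_v\Omega_v^{-1}$. If $\eps_v=0$ then $\Omega_v=1$, and the same bound is clear. We may therefore take
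\[
\beta_{iv}=\begin{cases}
T^C\Lambda_v\Omega_v^{-1}&\mbox{if $i\le\mu-k_v\lambda$},\\
T^C\Lambda_v\Omega_v^{e/k_v-1}&\mbox{otherwise}.
\end{cases}
\]
The exponent of $\Omega_v$ in $\prod_i\beta_{iv}$ is $e\lambda-\mu\le-\mu/2$. By \eqref{suit} and \eqref{epsv}, it follows that
\[
\prod_{v,i}\beta_{iv}\preceq\Bigl(Y^{(1+1/d)(D+2e-2)-(1-1/d)(D+2e)}\Bigr)^\mu\le Y^{-\mu}\le Y^{-2},
\]
where we have used $D+2e\le d/2$. Also $\beta_{iv}\preceq Y^{(3d+1)/2}$. Since $Y\ge T^{C_0}$, both stated bounds hold for large $C_0$.
\end{proof}

\subsection{Points of comparable height}

\begin{lem}\label{lem:window}
For each $Y\ge T^{C_0}$, the points of our class on $Z$ with $Y\le H(P)\le Y^{1+1/d}$ lie on a single $\cM$-hypersurface.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:vectors} with any system $G$ over $\Z$ that annihilates $Z$. Take any $\mu$ of the vectors $X(P,\omega_t)$ attached to these points. Their determinant $J$ is an $S$-integer. Computing it at $v$ in the coordinates $\ell_{iv}$, we find
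\[
\prod_{v\in S}|J|_v\le\mu!\prod_{v,i}\beta_{iv}\le\mu!/Y<1.
\]
Hence $J=0$. So all these vectors lie in one rational hyperplane.
\end{proof}

\subsection{Points of large height}

We use the following consequence of Evertse's quantitative Subspace Theorem.

\begin{thm}[\cite{Ev}]\label{subspace}
Let $S\ni\infty$ be a finite set of places of $\Q$, let $\mu\ge2$, and let $0<\eta<1$. For each $v\in S$ let $\ell_{1v},\ldots,\ell_{\mu v}$ be linear forms in $\mu$ variables with determinant $\pm1$, whose coefficients have height at most $h$ and lie in a number field of degree at most $k$. There is a constant $C=C(\mu,k,|S|,\eta)$ such that the primitive vectors $X\in\Z^\mu$ with
\[
\|X\|_\infty\ge(2h)^C\qquad\mbox{and}\qquad\prod_{v\in S}\prod_{i=1}^\mu|\ell_{iv}(X)|_v\le\|X\|_\infty^{-\eta}
\]
lie in at most $C$ hyperplanes of $\Q^\mu$.
\end{thm}

\begin{lem}\label{lem:large}
There is a constant $C_2$ such that, for every $(r,E)$-system $G$ over $\Z$, the zeros of $G$ in our class with $H(P)\ge(Bh(G))^{C_2}$ lie on $O(1)$ $\cM$-hypersurfaces.
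\end{lem}

\begin{proof}
The forms $\ell_{iv}$ depend on $G$ and the class, but not on $P$. Apply Lemma~\ref{lem:vectors} with $Y=H(P)$. A nonzero vector $X(P,\omega_t)$ can be written as $uX$, with $X\in\Z^\mu$ primitive and $u$ a nonzero $S$-integer. Since $\prod_{v\in S}|u|_v\ge1$, we have
\begin{equation}\label{small}
\prod_{v,i}|\ell_{iv}(X)|_v\le Y^{-1}\qquad\mbox{and}\qquad\|X\|_\infty=\prod_{v\in S}\|X\|_v\ll Y^{2d|S|}.
\end{equation}
Thus $X$ satisfies the second inequality of Theorem~\ref{subspace} with $\eta=1/(3d|S|)$.

By Lemma~\ref{lem:basis}, the vectors $X$ with $\|X\|_\infty\ge(Bh(G))^C$ therefore lie in $O(1)$ hyperplanes. For a smaller $X$, Liouville's inequality shows that each nonzero $|\ell_{iv}(X)|_v$ is at least $(Bh(G))^{-C}$. If $C_2$ is large, then \eqref{small} forces some $\ell_{iv}(X)$ to vanish. This confines $X$ to one of $\mu|S|$ further rational hyperplanes.

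Altogether we have at most $t_1$ hyperplanes, where the constant $t_1$ does not depend on $t_0$ or $C_0$. We take $t_0=et_1$. Then for each $P$, some $e$ of the vectors $X(P,\omega_t)$ lie in the same hyperplane, and $P$ lies on the corresponding $\cM$-hypersurface.
\end{proof}

\subsection{Conclusion}\label{sec:concl}

We first combine the two ranges of heights. No bound on the height of $Z$ is assumed.

\begin{prop}\label{step}
If $Z$ is suitable, then $\Sigma\cap Z$ is covered by $O(\log\log B)$ $\cM$-hypersurfaces. The points of height at least $B$ are covered by $O(1)$ of them.
\end{prop}

\begin{proof}
It suffices to treat one class. The heights between $T^{C_0}$ and $B$ lie in $O(\log\log B)$ intervals $[Y,Y^{1+1/d}]$, and Lemma~\ref{lem:window} applies to each.

For $Y\ge B$, let $\mathcal I(Y)$ be the space of polynomials over $\Q$ of degree at most $E$ that vanish at all points of $\Sigma\cap Z$ of height at most $Y$. It decreases as $Y$ grows, and its dimension is bounded. So there are $B=Y_0<Y_1<\cdots<Y_{l+1}=\infty$, with $l=O(1)$, such that $\mathcal I(Y)$ is constant on each $[Y_i,Y_{i+1})$.

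For each set $I$ of $r+1$ indices, the elements of $\mathcal I(Y_i)$ that involve only those variables form a nonzero space, because $Z$ is annihilated by an $(r,E)$-system. This space is cut out by linear equations coming from points of degree $e$ and height at most $Y_i$. Taking traces, we may write them with integer coefficients of size at most $Y_i^C$. By Cramer's rule, $\mathcal I(Y_i)$ therefore contains an $(r,E)$-system $G$ over $\Z$ with $h(G)\le Y_i^C$.

This system vanishes at all points of $\Sigma\cap Z$ of height less than $Y_{i+1}$. For a suitable constant $C$, Lemma~\ref{lem:large} now covers those of height in $[Y_i^C,Y_{i+1})$. Those of height in $[Y_i,Y_i^C]$ are covered by $O(1)$ applications of Lemma~\ref{lem:window}.
\end{proof}

We now choose the quadruples, by descending induction on $r$. Put $E_n=1$. Given $E_r$, let $g_r$ and $m_r$ be provided by Lemma~\ref{lem:g}. Choose $D_r$ so large that
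\[
\binom{D_r+r}{r}\ge2e\lambda_r,\qquad\mbox{where}\quad A_r=\lceil2e(D_r+2e)/\eps\rceil,\quad\lambda_r=m_rA_r^{r-1}.
\]
This is possible because the left side has order $D_r^r$ and the right side has order $D_r^{r-1}$. Put $E_{r-1}=E_rD_r$. Finally, let $d_0$ be the largest of the numbers $A_r$ and $\deg g_r$. It depends only on $n$, $e$ and $\eps$.

Let $d\ge d_0$. The quadruples $(r,E_r,A_r,\lambda_r)$ are admissible. Every $\Q$-irreducible $Z$ of dimension $r\ge1$ and degree at most $E_r$ is suitable: take for $\cM$ the monomials of degree at most $D_r$ in $r$ coordinates that are algebraically independent on $Z$. An $\cM$-hypersurface meets $Z$ in components of dimension $r-1$ and total degree at most $E_{r-1}$. Starting from $Z=\A^n$ and applying Proposition~\ref{step} in each dimension, we obtain
\begin{equation}\label{count}
\#\Sigma\ll(\log\log B)^n\qquad\mbox{and}\qquad\#\{P\in\Sigma:H(P)\ge B\}\ll1.
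\end{equation}
Since $T\le B^C$, the second bound with $B=\max\{3,h(F)\}$ proves Theorem~\ref{uniform}.

It remains to average over $F$. There are at most $T^C$ points of degree at most $e$ and height less than $T^{C_0}$. By \eqref{count}, we can therefore fix $0<\gamma<1/2$ such that, whenever $T(F)\le B^\gamma$, the members of \eqref{pencil} have $O(B^{1/2})$ close points of degree at most $e$ between them.

Call $F$ {\it exceptional} if $\Delta(F)=0$ or $T(F)>B^\gamma$. For a fixed nonzero polynomial $\Delta$, the set $\{|\Delta|_v\le\xi\}$ in a bounded real box, or in $\Z_p^N$, has measure $O(\xi^{\nu})$ for some $\nu>0$. The condition $|\Delta(F_v)|_v<B^{-\gamma}$ depends, up to a constant factor, only on $F/B$ to within $1/B$ when $v=\infty$. When $v=p$ it depends only on $F$ modulo a power of $p$ of size $O(B^\gamma)$. So the exceptional forms have proportion $O(B^{-\gamma\nu})$.

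If $F$ has a zero of degree at most $e<d$ on $L$, then $F(x_0,x_1,0,\ldots,0)$ is zero or reducible. The heights of two complementary factors have product $O(B)$, so these forms have proportion $O(B^{-1}\log B)$.

Any other close zero has $x_j\ne0$ for some $j\ge2$. Fix $j$, and group the forms of height at most $B$ into sets of $2B+1$ that differ only in the coefficient of $x_j^d$. A point with $x_j\ne0$ lies on at most one member of each set. If a set contains a form that is not exceptional, then only $O(B^{1/2})$ of its members have such a close zero. Every other set consists of exceptional forms. Summing over $j$ completes the proof of Theorem~\ref{main}.

\section{An explicit bound for plane curves}\label{sec:plane}

When $n=2$ we can replace Lemma~\ref{lem:g} by a Wronskian argument. The rest of Section~\ref{sec:pf} is unchanged.

\medskip
\begin{ProofOf}{Theorem~\ref{plane}}
Let $d\ge100e^4/\eps^2$, and put $D_0=\lceil10e^2/\eps\rceil\le11e^2/\eps$. It is enough to give finitely many admissible quadruples for which $\A^2$ is suitable with $D=D_0$, and every $\Q$-irreducible curve of degree at most $D_0$ is suitable.

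For $Z=\A^2$, let $\cM$ consist of all monomials of degree at most $D_0$. Thus $\mu=(D_0+1)(D_0+2)/2$. Put $A=\lambda=\lfloor\mu/(2e)\rfloor$. Then
\[
\frac{D_0^2}{4e}\le A\le\frac{(D_0+2)^2}{4}\le d.
\]
The quadruple $(2,1,A,A)$ is admissible, as we see by taking $g=y_1$. The first inequality in \eqref{suit} is clear. The second holds because $\eps A\ge\frac52eD_0$ and $D_0\ge8e$.

Next let $Z$ be a curve of degree $E\le D_0$, and put $A=d$ and $\lambda=E(E+3)/2$. Take an irreducible complex curve $g=0$ of degree $d$. Since $d>E$, the $\lambda+1$ monomials of degree at most $E$ are linearly independent on it. Their Wronskian is therefore nonzero at some smooth point, which we translate to the origin. No nonzero polynomial of degree at most $E$ vanishes there to order greater than $\lambda$ along the curve. So $(1,E,d,\lambda)$ is admissible.

Put $D=4eE$. Let $\cM$ consist of the monomials of degree at most $D$ that are not divisible by the leading monomial of the equation of $Z$, in the graded lexicographic order. They are linearly independent on $Z$, and their number is
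\[
\mu=\binom{D+2}{2}-\binom{D-E+2}{2}=\frac{(8e-1)E^2+3E}{2}\ge eE(E+3)=2e\lambda.
\]
Finally,
\[
2e(D+2e)=e^2(8E+4)\le92e^4/\eps\le\eps d,
\]
so \eqref{suit} holds in this case too.
\end{ProofOf}

\end{document}
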